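\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\O{\mathcal O}
\def\G{\mathcal G}
\def\T{\mathcal T}
\def\f{\mathfrak f}
\def\D{\mathfrak D}
\def\GL{{\rm GL}}
\def\SO{{\rm SO}}
\def\Sp{{\rm Sp}}
\def\Mp{{\rm Mp}}
\def\Aut{{\rm Aut}}
\def\Sym{{\rm Sym}}
\def\diag{{\rm diag}}
\def\pr{{\rm pr}}
\def\alg{{\rm alg}}
\def\N{{\rm N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\title[Integrality and square classes of critical values]{On the integrality and the square classes of \\ critical values of $L$-functions for $\GL_{2n}$}
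\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Grobner and Raghuram proved that the critical values of $L(s,\Pi\otimes\chi)$ become algebraic after division by a period and a power of a Gauss sum. Here $\Pi$ is a cohomological cusp form of symplectic type on $\GL_{2n}$ over a totally real field, and $\chi$ has finite order. We sharpen their theorem in two ways. Firstly, these algebraic numbers are integral up to an explicit power of the conductor of $\chi$ and a constant independent of $\chi$. Secondly, at the centre of a self-dual $L$-function they are squares: the quadratic characters fall into finitely many classes, and on each class the normalized central value is a fixed period times the square of an integer of the rationality field of $\Pi$. This extends a theorem of Waldspurger from $\GL_2$ to $\GL_{2n}$, with no condition on the weight or the level. It applies to the odd symmetric powers of elliptic curves and to Siegel modular forms of genus two.
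\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a totally real field $F$ and a cuspidal automorphic representation $\Pi$ of $\GL_{2n}(\A)$ which is cohomological of weight $\mu=(\mu_{v,i})$ and has an $(\eta,\psi)$-Shalika model. The main theorem of Grobner--Raghuram \cite[Thm.\ 7.1.2]{GR} provides a period $\Omega(\Pi,m,\epsilon)$, for each critical point $\frac12+m$ and each signature $\epsilon$, such that
$$
L^{\alg}(m,\chi):=\frac{L(\frac12+m,\Pi\otimes\chi)}{\G(\chi)^n\,\Omega(\Pi,m,\epsilon_\chi)}\ \in\ \Q(\Pi,\eta,\chi)
$$
for all Hecke characters $\chi$ of finite order. The present paper asks which elements of this number field can occur.

Later work has clarified the period. Januszewski \cite{Jan}, Jiang--Sun--Tian \cite{JST} and Jiang--Liu--Sun--Tian \cite{JLST} determined its dependence on $m$, and the last two papers allow other number fields. Their conclusion is again that a quotient lies in a number field. For $n=1$ much more is known about the quotient itself. Modular symbols control its denominator as $\chi$ varies, and Waldspurger \cite{Wal} showed that suitably normalized ratios of central values of quadratic twists are squares in $\Q(\Pi)$. These two facts reflect that the order of a Tate--Shafarevich group should be an integer and a square. We prove both for $\GL_{2n}$.

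\smallskip

Write $\f_\chi$ for the conductor of $\chi$, and view each archimedean place $v$ as an embedding of $F$ in $\C$. Our first result is Thm.\ \ref{thm:int}.

\begin{thma}
Put $t_v(m)=\sum_{i=1}^n(\mu_{v,i}+m+i)$. There is an integer $B\geq1$ such that
$$
B\cdot L^{\alg}(m,\chi)\cdot\prod_{v\mid\infty}v(\f_\chi)^{t_v(m)}
$$
consists of algebraic integers, for every critical point $\frac12+m$ and every $\chi$ of finite order.
\end{thma}

The character may ramify anywhere, including at the bad places of $\Pi$. The exponent cannot be lowered in general; see Sect.\ \ref{sect:sharp}.

Now suppose that $\eta=1$, so that $\Pi$ is self-dual and $s=\frac12$ is critical. Let $S$ consist of the archimedean places, the dyadic places and the places where $\Pi$ ramifies. By a {\it class} we mean a fibre of the map from $F^\times$ to the finite group $\prod_{v\in S}F_v^\times/F_v^{\times2}$. For $a\in F^\times$ let $\chi_a$ be the character attached to $F(\sqrt a)/F$, let $\f_a$ be its conductor, and put $a^\mu=\prod_{v\mid\infty}v(a)^{\mu_{v,1}+\dots+\mu_{v,n}}$. Our second and main result is Thm.\ \ref{thm:square}.

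\begin{thmb}
Let $n\geq2$ and $\eta=1$. For every class $\mathcal C$ there is an $\Omega_{\mathcal C}\in\C^\times$ such that for all integers $a$ of $F$ in $\mathcal C$
$$
a^\mu\,\N(\f_a)^{n^2/2}\,L(\tfrac12,\Pi\otimes\chi_a)\ =\ \Omega_{\mathcal C}\cdot c(a)^2,
$$
where $c(a)$ is an algebraic integer in $\Q(\Pi)$.
\end{thmb}

For example, let $A/\Q$ be an elliptic curve without complex multiplication, and let $D$ run through the fundamental discriminants of a class. Then $|D|^{n^2/2}L(n,\Sym^{2n-1}A\otimes\chi_D)$ is a constant times the square of a rational integer (Cor.\ \ref{cor:sym}).

\smallskip

Theorem A comes from the modular symbols of \cite{GR}, translated by a unipotent element that depends on $\chi$. Such translates go back to Ash--Ginzburg \cite{AG}. They were used to construct Stickelberger elements and $p$-adic $L$-functions by Gehrmann \cite{Geh}, Dimitrov--Januszewski--Raghuram \cite{DJR} and Barrera--Dimitrov--Williams \cite{BDW}. What we add here is the uniformity over all conductors and all primes.

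Those modular symbols compute the $L$-value itself and not its square root, so Theorem B needs another method. We descend $\Pi$ to a representation $\pi$ of $\SO(V)$, where $\dim V=2n+1$. For each $a$ we twist $\pi$ by $\chi_a$ through the spinor norm, and we lift the twist to $\Mp_{2n}$ using the additive character $\psi(a\,\cdot)$. Within a class all these theta lifts lie in a single irreducible representation. At the primes dividing $\f_a$ we use a Schwartz function supported on the bases of maximal isotropic subspaces modulo the prime. With this choice the lifts for $a_1$ and $a_2$ are proportional, and the Rallis inner product formula shows that their ratio $c$ satisfies
$$
|c|^2=\frac{\N(\f_{a_2})^{n^2/2}\,L(\frac12,\Pi\otimes\chi_{a_2})}{\N(\f_{a_1})^{n^2/2}\,L(\frac12,\Pi\otimes\chi_{a_1})}.
$$
This is the main identity, Thm.\ \ref{thm:mainid}. A Fourier coefficient then exhibits $c$ as a ratio of two finite sums of values of forms in $\pi$. If $V$ is totally definite, these are values of algebraic modular forms. For some $n$ and $[F:\Q]$ a sign forces the signature $(2n-1,2)$ at one place. In that case we use jets of holomorphic forms at CM points, together with the reciprocity law.

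For $n=1$ our Schwartz function is the genus character of Kohnen \cite{Koh} and Gross--Kohnen--Zagier \cite{GKZ}, and twisted ternary theta series of this kind occur in Mao--Rodriguez-Villegas--Tornar\'\i a \cite{MRT}. For $n=2$, B\"ocherer's formula, proved by Furusawa--Morimoto \cite{FM}, expresses the central values of imaginary quadratic twists through squares of sums of Fourier coefficients of Siegel modular forms. We know of no earlier result like Theorem B for general $\Pi$ when $n\geq3$.

Theorem B uses Arthur's classification for odd orthogonal groups, directly and through \cite{GI}, and so rests on the same foundations as \cite{Art}. Theorem A does not use it. We do not compare the constants $\Omega_{\mathcal C}$ of different classes modulo squares; see Sect.\ \ref{sect:BK}.

\section{Notation and conventions}

\subsection{}
Let $d=[F:\Q]$, let $\O$ be the ring of integers of $F$, and let $\D$ be the different. At a finite place $v$ we have the maximal ideal $\wp_v=\varpi_v\O_v$ of norm $q_v$, and $\D\O_v=\wp_v^{e_v}$. The character $\psi$ of $F\backslash\A$ is the standard one, so $\psi_v$ has conductor $\wp_v^{-e_v}$. The set of archimedean places is $S_\infty$. For a fractional ideal $\mathfrak a$ and $v\in S_\infty$, we write $v(\mathfrak a)$ for the module generated by the image of $\mathfrak a$ over the ring $\overline\Z\subset\C$ of algebraic integers. Thus $\prod_v v(\mathfrak a)=\N(\mathfrak a)\overline\Z$. Global $L$-functions carry no archimedean factors.

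\subsection{}
Let $\chi$ be a Hecke character of finite order, with signature $\epsilon_\chi$ and conductor $\f_\chi=\prod\wp_v^{c_v}$. For $v\mid\f_\chi$ put $y_v=\varpi_v^{-c_v-e_v}$, and set
$$
\G(\chi_v)=\sum_{u\in(\O_v/\wp_v^{c_v})^\times}\chi_v(u)^{-1}\psi_v(y_vu),\qquad \G(\chi)=\prod_{v\mid\f_\chi}\G(\chi_v).
$$
This is the Gauss sum of \cite{GR} up to a factor in $\Q(\chi)^\times$. One has
\begin{equation}\label{eq:gauss}
\G(\chi_v)\,\G(\chi_v^{-1})=\chi_v(-1)\,q_v^{c_v}.
\end{equation}

\subsection{}
Put $G=\GL_{2n}$, and let $H=\GL_n\times\GL_n$ be the block diagonal subgroup. As in \cite{GR}, $\Pi$ has cohomology with coefficients in the dual $E_\mu^{\sf v}$ of the representation of highest weight $\mu$. There is an integer ${\sf w}$ with $\mu_{v,i}+\mu_{v,2n+1-i}={\sf w}$, and $\eta|\cdot|^{-\sf w}$ has finite order. The point $\frac12+m$ is critical if and only if $-\mu_{v,n}\leq m\leq-\mu_{v,n+1}$ for all $v\in S_\infty$. In the notation of \cite{GR}, the period of the introduction is
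$$
\Omega(\Pi,m,\epsilon)=\omega^{(-1)^{n+m-1}\epsilon}(\Pi_f)\,\omega(\Pi_\infty,m).
$$

Put $|\mu_v|=\mu_{v,1}+\dots+\mu_{v,n}$. For $b=(b_v)\in(F\otimes_\Q\C)^\times$ put $b^\mu=\prod_v b_v^{|\mu_v|}$. Let $\Aut(\C)$ act on $F\otimes_\Q\C$ through the second factor. If $\sigma$ fixes $\Q(\Pi)$, then $\mu_{\sigma v}=\mu_v$ for all $v$, and so
\begin{equation}\label{eq:bmu}
\sigma(b^\mu)=({}^\sigma b)^\mu .
\end{equation}
In particular $a^\mu\in\Q(\Pi)$ for $a\in F^\times$.

\section{Shalika models and bounded denominators}

In this section we fix a critical point $\frac12+m$.

\subsection{Local zeta integrals}
Let $v$ be finite, and give $\GL_n(\O_v)$ volume $1$. For $\xi$ in the Shalika model of $\Pi_v$ put $\xi^\flat(h)=\xi(\diag(h,1))$ and
$$
\zeta_v(s,\xi,\chi_v)=\int_{\GL_n(F_v)}\xi^\flat(h)\,\chi_v(\det h)\,|\det h|^{s-1/2}\,dh .
$$
By Friedberg--Jacquet \cite[Props.\ 3.1, 3.2]{FJ} (see also \cite[Sect.\ 2]{JST}), for each $\chi_v$ there is a $\xi$ with $\zeta_v(s,\xi,\chi_v)=L(s,\Pi_v\otimes\chi_v)$ identically in $s$. If $\Pi_v$, $\eta_v$, $\psi_v$ and $\chi_v$ are unramified, the spherical vector with $\xi(1)=1$ has this property.

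Write $u(X)=\left(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right)$ for $X\in{\rm M}_n$. Then
$$
(u(X)\xi)^\flat(h)=\psi_v(\tr hX)\,\xi^\flat(h).
$$
This has two consequences. If $\xi$ is spherical and $e_v=0$, then $\xi^\flat$ is supported in ${\rm M}_n(\O_v)$. Moreover, by integration over $X$, the non-zero space of all $\xi^\flat$ is stable under multiplication by $C_c^\infty({\rm M}_n(F_v))$. As it is also stable under right translation, it contains $C_c^\infty(\GL_n(F_v))$.

The following evaluation of a matrix Gauss sum is classical.

\begin{lem}\label{lem:birch}
Let $\chi_v$ have conductor $\wp_v^c$ with $c\geq1$. Suppose that $\xi^\flat$ is right $\GL_n(\O_v)$-invariant, is supported in ${\rm M}_n(\O_v)$, and has $\xi^\flat(1)=1$. Then
$$
\zeta_v(s,u(y_v1_n)\xi,\chi_v)=\frac{q_v^{cn(n-1)/2}\,\G(\chi_v^{-1})^n}{\#\GL_n(\O_v/\wp_v^c)} .
$$
\end{lem}

\begin{proof}
Let $h\in{\rm M}_n(\O_v)$ be singular modulo $\wp_v$. Choose an idempotent $X\in{\rm M}_n(\O_v)$ of rank one with $hX\equiv0 \bmod\wp_v$. Choose a unit $t\equiv1\bmod\wp_v^{c-1}$ with $\chi_v(t)\neq1$. Then $k_0=1+(t-1)X$ has determinant $t$, and $hk_0\equiv h\bmod\wp_v^c$. The substitution $k\mapsto k_0k$ shows that the integral of $\psi_v(y_v\tr hk)\chi_v(\det k)$ over $\GL_n(\O_v)$ vanishes. So only the coset $\GL_n(\O_v)$ contributes.

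It remains to sum $\psi_v(y_v\tr k)\chi_v(\det k)$ over $\GL_n(\O_v/\wp_v^c)$. Replace $k$ by $k\nu$ and average over upper triangular unipotent $\nu$. This removes every $k$ that is not upper triangular. The upper triangular $k$ give the stated numerator.
\end{proof}

\subsection{Finitely many vectors for all characters}\label{sect:families}
Fix a principal congruence subgroup of $G(\A_f)$ which is so small that its arithmetic groups act freely modulo the centre, and that the units of $F$ in it are totally positive. Let $\Sigma$ be the set of finite places which divide its level or where $\Pi$, $\eta$ or $\psi$ ramifies. For $v\in\Sigma$, let $\mathcal X_v$ consist of the trivial character of $\O_v^\times$ and the restrictions of those $\chi_v$ with $L(s,\Pi_v\otimes\chi_v)\neq1$. This set is finite.

We split the characters $\chi$ into finitely many {\it families}. A family prescribes $\epsilon_\chi$, and at each $v\in\Sigma$ it either prescribes $\chi_v|_{\O_v^\times}$ as an element of $\mathcal X_v$, or requires that it lie outside $\mathcal X_v$. Fix a family, and choose $\xi=\otimes\xi_v$ as follows.
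\begin{enumerate}
\item[(a)] For $v\notin\Sigma$, take the spherical vector with $\xi_v(1)=1$.
\item[(b)] If $\chi_v|_{\O_v^\times}$ is prescribed, take $\xi_v$ with $\zeta_v(s,\xi_v,\chi_v)=L(s,\Pi_v\otimes\chi_v)$. An unramified twist is a shift of $s$, so one vector serves the whole family.
\item[(c)] At the remaining places, let $\xi_v^\flat$ be the characteristic function of $\GL_n(\O_v)$.
\end{enumerate}
Let $\Sigma(\chi)$ consist of the places of type (c) and the places of type (a) dividing $\f_\chi$. The local $L$-factor is $1$ at these places. Put $g_\chi=\prod_{v\in\Sigma(\chi)}u(y_v1_n)$.

Let $K$ be a principal congruence subgroup of level $\prod_{v\in\Sigma}\wp_v^{r_v}$ which fixes $\xi$ and lies in the subgroup chosen above. We take $r_v$ at least as large as the conductor exponents of $\eta_v$ and of the members of $\mathcal X_v$, and put $r_v=0$ outside $\Sigma$. Let $K_\chi=H(\A_f)\cap g_\chi Kg_\chi^{-1}$. At $v\in\Sigma(\chi)$ it consists of the $(k_1,k_2)\in H(\O_v)$ with
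$$
k_1\equiv1\bmod\wp_v^{r_v},\qquad k_1\equiv k_2\bmod\wp_v^{r_v+c_v+e_v}.
$$
Hence $K_\chi$ lies in the kernel of
$$
\nu_\chi(h_1,h_2)=(\chi|\cdot|^m)(\det h_1/\det h_2)\ \eta(\det h_2)^{-1}.
$$
Also, $\vol(K_\chi)^{-1}$ is a constant times $\prod_{v\in\Sigma(\chi)}\#\GL_n(\O_v/\wp_v^{c_v})$. Here and below, constants may depend on the family but not on $\chi$. The places of type (b) contribute constant factors to $\G(\chi)$ and $\f_\chi$. So Lem.\ \ref{lem:birch} and \eqref{eq:gauss} give, with a constant $C_1\neq0$,
\begin{equation}\label{eq:zetaf}
\frac{\zeta_f(\frac12+m,g_\chi\xi,\chi)}{\vol(K_\chi)}=\pm\,C_1\,\N(\f_\chi)^{n(n+1)/2}\,\frac{L(\frac12+m,\Pi\otimes\chi)}{\G(\chi)^n}.
\end{equation}

\subsection{Modular symbols}\label{sect:symbols}
We use the constructions of \cite[Sect.\ 6]{GR}. Let $S_K^G$ be the locally symmetric space of level $K$, and put $q_0=d(n^2+n-1)$. The map $h\mapsto hg_\chi$ induces a proper map $j_\chi:\tilde S^H_{K_\chi}\to S_K^G$ from an oriented manifold of dimension $q_0$. Its components $Y_x$ are indexed by $x\in H(F)^+\backslash H(\A_f)/K_\chi$, where $+$ means that both determinants are totally positive.

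Since $\frac12+m$ is critical, there is a non-zero linear form $\T=\otimes\T_v$ on $E_\mu^{\sf v}$ which transforms under $H$ by $\det(h_1)^m\det(h_2)^{-m-\sf w}$ at each $v\in S_\infty$ \cite[Prop.\ 6.3.1]{GR}. The vector $\xi$ and the sign $(-1)^{n+m-1}\epsilon_\chi$ define a class $\vartheta\in H_c^{q_0}(S_K^G,\mathcal E_\mu^{\sf v})$, which depends only on the family. We have
\begin{equation}\label{eq:symbol}
\sum_x\nu_\chi(x)\int_{Y_x}\T(j_\chi^*\vartheta)=C_2\,\frac{\zeta_f(\frac12+m,g_\chi\xi,\chi)}{\vol(K_\chi)} .
\end{equation}
This is the computation in the proof of \cite[Thm.\ 6.7.1]{GR}, made for $\Pi\otimes\chi|\cdot|^m$ and the vector $g_\chi\xi$. Namely, the left side is an integral of a cusp form against $\nu_\chi$ over $Z_G(\A)H(F)\backslash H(\A)$, and this unfolds by \cite[Prop.\ 2.3]{FJ}. The constant $C_2$ has two factors. One is a volume depending only on $K_\chi\cap Z_G(\A_f)=K\cap Z_G(\A_f)$. The other is an archimedean integral, which is non-zero by Sun's theorem \cite[Sect.\ 6.6]{GR}.

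Let $k\subset\C$ be the Galois closure of $F$. Choose $\O_k$-lattices $\mathcal L_v\subset E_{\mu_v}^{\sf v}$ which are representations of the group scheme $\GL_{2n}$ over $\O_k$. Put $\mathcal L=\otimes\mathcal L_v$, and scale $\T_v$ so that $\T_v(\mathcal L_v)\subset\O_k$. The lattices $g\mathcal L$, for $g\in G(\A_f)$, form a local system of $\O_k$-modules on $S_K^G$. Call a class {\it integral} if it comes from the compactly supported cohomology of this local system.

\begin{lem}\label{lem:lattice}
If $\vartheta'$ is integral, then
$$
\nu_\chi(x)\int_{Y_x}\T(j_\chi^*\vartheta')\ \in\ \prod_{v\in S_\infty}v(\f_\chi\D)^{-|\mu_v|-nm}.
$$
\end{lem}

\begin{proof}
The integral lies in the fractional ideal
$$
\T(xg_\chi\mathcal L)=|\det x_1|^{-m}|\det x_2|^{m+\sf w}\,\T(g_\chi\mathcal L).
$$
Multiplication by $\nu_\chi(x)$ cancels the absolute values and leaves a root of unity. It remains to bound $\T(g_\chi\mathcal L)$.

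Grade $\mathcal L_v$ by the cocharacter $t\mapsto\diag(t1_n,1_n)$. All its weights are at least $-|\mu_v|$, and $\T_v$ vanishes outside the weight $nm$. If $e\in\mathcal L_v$ has weight $j$, then $u(y1_n)e=\sum_{l\geq0}y^le_l$ with $e_l\in\mathcal L_v$ of weight $j+l$. Thus $\T_v(u(y1_n)e)$ is a polynomial in $y$ over $\O_k$ of degree at most $|\mu_v|+nm$. The entries of $g_\chi$ lie in $(\f_\chi\D)^{-1}\widehat\O$, and the lemma follows.
\end{proof}

\subsection{The integrality theorem}

\begin{thm}\label{thm:int}
Let $\Pi$ be cohomological and cuspidal with an $(\eta,\psi)$-Shalika model, and put $t_v(m)=|\mu_v|+nm+n(n+1)/2$. There is an integer $B\geq1$ such that
$$
B\cdot L^{\alg}(m,\chi)\prod_{v\in S_\infty}v(\f_\chi)^{t_v(m)}\subset\overline\Z
$$
for all critical points $\frac12+m$ and all Hecke characters $\chi$ of finite order.
\end{thm}

\begin{proof}
It suffices to treat one $m$ and one family. Write $\vartheta$ as a finite sum $\sum z_i\vartheta_i$ with $z_i\in\C$ and $\vartheta_i$ integral. Put $\Omega=\Omega(\Pi,m,\epsilon_\chi)$. By \eqref{eq:zetaf}, \eqref{eq:symbol} and Lem.\ \ref{lem:lattice}, there is a constant $C_3\neq0$ with
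$$
C_3\,\Omega\cdot L^{\alg}(m,\chi)\prod_v v(\f_\chi)^{t_v(m)}\subset\sum_i\overline\Z\,z_i .
$$
Choose a $\overline\Q$-linear map $\lambda:\C\to\overline\Q$ with $\lambda(C_3\Omega)=1$. Since $L^{\alg}(m,\chi)$ is algebraic by \cite[Thm.\ 7.1.2]{GR}, applying $\lambda$ shows that any common denominator $B$ of the $\lambda(z_i)$ will do.
\end{proof}

\section{The main identity: a comparison of two theta lifts}

In Sects.\ 4--6 we assume $\eta=1$ and $n\geq2$. Then ${\sf w}=0$ and $\mu_{v,n}\geq0$. Put $\E=\Q(\Pi)$. It is a subfield of $\R$, because $\overline\Pi\cong\Pi^{\sf v}\cong\Pi$. Let $S$ be as in the introduction, and let $S_f$ be its set of finite places.

\subsection{The quadratic space}\label{sect:V}
We take a quadratic space $V$ over $F$ of dimension $2n+1$ and determinant $1$, split at all finite places, of one of the following two kinds.
\begin{itemize}
\item {\it Definite case:} $V$ is totally positive definite.
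\item {\it Indefinite case:} $V$ has signature $(2n-1,2)$ at a place $v_0$ for which $[\E\,v_0(F):\E]$ is odd, and it is positive definite at the other real places.
\end{itemize}
Such a space exists. Start from the split space of determinant $1$ and make every real completion positive definite. This changes all real Hasse invariants by the same sign. So the new collection comes from a global space, except possibly when $d$ is odd. If it does not, the signature $(2n-1,2)$ at one place $v_0$ restores the product formula. As $d$ is then odd, $\E\otimes_\Q F$ has a factor of odd degree over $\E$, and this provides $v_0$.

Put $G'=\SO(V)$. Choose a lattice $L\subset V$ which is self-dual at all $v\notin S$. Put $K'_v=\SO(L_v)$ and $K'^S=\prod_{v\notin S}K'_v$. For these $v$, both $L_v$ and $K'_v$ get volume $1$. Composing $\chi_a$ with the spinor norm gives an automorphic character $\tilde\chi_a$ of $G'(\A)$.

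\subsection{Descent to $\SO(V)$}
Every $\Pi_v$ is tempered \cite[Thm.\ 2.1.1]{BLGGT}, and $\Pi$ is a simple generic parameter for $G'$. For such a parameter the multiplicity formula \cite{Art,Tai,Ish} says the following. The discrete automorphic representations of $G'(\A)$ having the Satake parameters of $\Pi$ almost everywhere are exactly the tensor products of members of the local $L$-packets of $\Pi$. Each occurs once.

At a finite place the packet has exactly one generic member \cite{Art,Ato}, which we call $\pi_v$. For $v\notin S$ it is an irreducible unitary unramified principal series. At a definite real place, $\pi_v$ has highest weight $(\mu_{v,1},\dots,\mu_{v,n})$. At $v_0$ we take the member whose restriction to the identity component is the sum of a holomorphic and an antiholomorphic discrete series. Then $\pi=\otimes\pi_v$ occurs in the discrete spectrum, and it is cuspidal because it is tempered.

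\begin{lem}\label{lem:stable}
The space $\pi$ is stable under complex conjugation. If $\sigma\in\Aut(\C/\E)$ and $\pi_\infty\otimes{}^\sigma\pi_f$ is cuspidal automorphic, then it equals $\pi$.
\end{lem}

\begin{proof}
For both $\SO_{2n+1}$ and $\GL_{2n}$, twisting an unramified representation by $\sigma$ applies $\sigma$ to its Satake eigenvalues multiplied by $q_v^{1/2}$. So both $\overline\pi$ and $\pi_\infty\otimes{}^\sigma\pi_f$ are nearly equivalent to $\pi$. Both have archimedean component $\pi_\infty$ and are generic at all finite places. The facts just recalled give the lemma.
\end{proof}

\subsection{Theta lifts}\label{sect:theta}
We view $y\in V^n$ as a linear map $F^n\to V$ and write $Q(y)$ for its Gram matrix. For $a\in F^\times$ let $\omega_a$ be the Weil representation of $\Mp_{2n}(\A)\times G'(\A)$ on $\mathcal S(V^n(\A))$ attached to $\psi(a\,\cdot)$. The group $G'$ acts by $\phi\mapsto\phi(h^{-1}\,\cdot)$. The Siegel unipotent radical $N$, identified with symmetric matrices $\beta$, acts by multiplication by $\psi(a\tr\beta Q(y))$. The opposite radical $N^-$ acts in the same way on the Fourier transform, up to a sign and a power of $2$ in $\beta$. An element $t\in{\rm SL}_n$ of the Levi factor acts by $\phi\mapsto\phi(\,\cdot\,t)$. For $f\in\pi$ put
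$$
\theta_a(f,\phi)(g)=\int_{G'(F)\backslash G'(\A)}\ \sum_{y\in V^n}(\omega_a(g)\phi)(h^{-1}y)\ \tilde\chi_a(h)f(h)\,dh .
$$
Let $\Theta_a$ be the representation generated by these functions. We use the following known results.

\smallskip

(T1) {\it Local correspondence} \cite{How,AB,GS,GT}. For every irreducible representation $\tau$ of $G'(F_v)$, exactly one irreducible genuine representation of $\Mp_{2n}(F_v)$ receives a non-zero $G'(F_v)$-invariant intertwining map from $\omega_{a,v}\otimes\tau$. This map is unique up to a scalar. At a finite place, the principal series induced from unitary characters $\xi_1,\dots,\xi_n$ corresponds to the genuine principal series induced from the same characters and the Weil index of $\psi_v(a\,\cdot)$.

Replacing $\psi$ by $\psi(a\,\cdot)$ multiplies the Weil index character by $\chi_a$. Twisting by $\tilde\chi_a$ multiplies each $\xi_i$ by $\chi_a$. Therefore {\it for $v\notin S$ the lift of $\pi_v\otimes\tilde\chi_{a,v}$ under $\omega_{a,v}$ does not depend on $a$.}

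\smallskip

(T2) {\it Multiplicity one.} As $\pi$ is tempered, its twists have no theta lift to $\Mp_{2r}$ for $r<n$. By the tower property $\Theta_a$ is cuspidal, so by (T1) it is zero or irreducible. It lies in the part of the discrete spectrum of $\Mp_{2n}$ with the generic parameter $\Pi$. That part is multiplicity-free by Gan--Ichino \cite[Thms.\ 1.1, 1.4]{GI}; see also \cite{Ish}.

\smallskip

(T3) {\it The Rallis inner product formula} \cite{GQT,Yam}, in the form used in \cite{FM}. The integrals
$$
Z_{a,v}(f_v,\phi_v)=\int_{G'(F_v)}\langle\phi_v(h^{-1}\,\cdot),\phi_v\rangle\ \tilde\chi_{a,v}(h)\,\langle\pi_v(h)f_v,f_v\rangle\,dh
$$
converge absolutely. For finite $v$ they are not identically zero, since the local lift is non-zero. Put $\Delta_v=\prod_{i=1}^n(1-q_v^{-2i})^{-1}$. If $v\notin S$, $\chi_{a,v}$ is unramified, $f_v$ is a spherical unit vector and $\phi_v={\bf 1}_{L_v^n}$, then $Z_{a,v}=L(\frac12,\Pi_v\otimes\chi_{a,v})/\Delta_v$. For factorizable data and large finite $S'$,
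$$
\|\theta_a(f,\phi)\|^2=C\,\frac{L^{S'}(\frac12,\Pi\otimes\chi_a)}{\prod_{v\notin S'}\Delta_v}\prod_{v\in S'}Z_{a,v}(f_v,\phi_v),
$$
where $C>0$ depends only on the measures. In particular $C$ does not depend on $a$: the representation $\omega_a$ is the conjugate of $\omega_1$ by an $F$-rational similitude, and this conjugation preserves Petersson norms.

\subsection{A choice of Schwartz functions outside $S$}
Let $v\notin S$. We drop $v$ from $\wp_v$, $\varpi_v$ and $q_v$, and put $\overline V=L_v/\wp L_v$. Let ${\rm sp}:\SO(\overline V)\to\{\pm1\}$ be the spinor norm. If $\ord_v(a)$ is odd, then $\tilde\chi_{a,v}$ restricts to ${\rm sp}$ on $K'_v$.

\begin{lem}\label{lem:finite}
The functions $\varphi$ on $\overline V^n$ with $\varphi(hy)={\rm sp}(h)\varphi(y)$ form a line. It is spanned by a function which is $\pm1$ on the bases of maximal isotropic subspaces and $0$ elsewhere. This function satisfies $\varphi(yg)=-\varphi(y)$ for all $g\in\GL_n(\mathbb F_q)$ of non-square determinant.
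\end{lem}

\begin{proof}
Let $Y$ be the span of $y$. The non-degenerate quotient of $Y^\perp$ has dimension $2n+1-\dim Y-\dim(Y\cap Y^\perp)$. This is at least $2$ unless $Y$ is maximal isotropic. If it is at least $2$, then $y$ is fixed by the rotations of a non-degenerate plane. The character ${\rm sp}$ is non-trivial on these, so $\varphi(y)=0$.

By Witt's theorem, the bases of maximal isotropic subspaces form a single orbit. The stabilizer is unipotent, hence of odd order, so the orbit carries a function as required. The last claim holds because the spinor norm on the Levi factor $\GL(Y)$ is the determinant modulo squares.
\end{proof}

Regard this $\varphi$ as a function on $V_v^n$ supported in $L_v^n$, and define
$$
\phi_{a,v}(y)=\begin{cases}{\bf 1}_{L_v^n}(\varpi^jy)&\text{if }\ord_v(a)=2j,\\ \varphi(\varpi^jy)&\text{if }\ord_v(a)=2j-1.\end{cases}
$$
It takes values in $\{0,\pm1\}$ and transforms under $K'_v$ by $\tilde\chi_{a,v}$. Let $\tilde K_v\subset\Mp_{2n}(F_v)$ be generated by $N(\wp^{-e_v})$ and $N^-(\wp^{e_v})$. It projects onto a hyperspecial subgroup. By the Iwasawa decomposition, it fixes at most a line in a genuine principal series. Put $M=n(2n+1)=\dim V^n$.

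\begin{prop}\label{prop:local}
The function $\phi_{a,v}$ is fixed by $\omega_{a,v}(\tilde K_v)$. For a spherical unit vector $f_v$,
$$
Z_{a,v}(f_v,\phi_{a,v})=|a|_v^{-M/2}\,\N(\f_{a,v})^{n^2/2}\,L(\tfrac12,\Pi_v\otimes\chi_{a,v})/\Delta_v .
$$
\end{prop}

\begin{proof}
The map $\phi\mapsto\phi(b\,\cdot)$ intertwines $\omega_{a,v}$ with $\omega_{ab^2,v}$ and multiplies $Z$ by $|b|_v^{-M}$. So we may assume $j=0$. If $a$ is a unit, the invariance is standard and the formula is part of (T3).

Let $\ord_v(a)=-1$, so that $\psi'=\psi_v(a\varpi^{-e_v}\,\cdot)$ has conductor $\wp$. Invariance under $N(\wp^{-e_v})$ means that $Q\equiv0\bmod\wp$ on the support of $\varphi$, which is true. Invariance under $N^-(\wp^{e_v})$ means the same for the $\psi'$-Fourier transform of $\varphi$. That transform is again a function on $\overline V^n$ transforming by ${\rm sp}$. By Lem.\ \ref{lem:finite} it is a multiple of $\varphi$. This proves the first claim.

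Next we show that $\langle\varphi(h^{-1}\,\cdot),\varphi\rangle=0$ for $h\notin K'_v$. By the Cartan decomposition we may assume that $L_v=\O_ve_+\oplus L_0\oplus\O_ve_-$, where $e_\pm$ is a hyperbolic pair orthogonal to $L_0$, and that in the resulting coordinates
$$
h^{-1}(\alpha,y_0,\beta)=(\varpi^l\alpha,\,h_0^{-1}y_0,\,\varpi^{-l}\beta),\qquad \alpha,\beta\in F_v^n,\quad l\geq1 .
$$
If $\varphi(h^{-1}y)\varphi(y)\neq0$, then $\alpha$ is integral and $\beta\equiv0\bmod\wp$. Moreover $\varphi(h^{-1}y)$ does not depend on $\alpha\in\O_v^n$. So it suffices to show that $\sum_{\alpha\in\mathbb F_q^n}\varphi(\alpha,y_0,0)=0$. If some term is non-zero, then $y_0$ spans an isotropic subspace of $L_0/\wp L_0$, and so has rank at most $n-1$. Then $y_0g=y_0$ for some $g\in\GL_n(\mathbb F_q)$ of non-square determinant. The substitution $\alpha\mapsto\alpha g$ changes the sign of the sum, which therefore vanishes.

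It follows that $Z_{a,v}=\|\varphi\|^2$. The support of $\varphi$ in $\overline V^n$ has
$$
\#\GL_n(\mathbb F_q)\cdot\prod_{i=1}^n(q^i+1)=q^{(3n^2+n)/2}/\Delta_v
$$
elements. Hence $Z_{a,v}=q^{(3n^2+n)/2-M}/\Delta_v=q^{-M/2}q^{n^2/2}/\Delta_v$. This is the claim, because $|a|_v=\N(\f_{a,v})=q$ and the local $L$-factor is $1$.
\end{proof}

\subsection{The main identity}\label{sect:mainid}
Let $a_1,a_2$ lie in the same class, and assume $L(\frac12,\Pi\otimes\chi_{a_i})\neq0$ for $i=1,2$. Choose $b_v\in F_v$ with $b_v^2=a_2/a_1$ for each $v\in S$, and put $b_S=(b_v)_{v\in S}$. For $\phi_S\in\mathcal S(V^n(F_S))$ put
$$
\phi_1=\phi_S\otimes\bigotimes_{v\notin S}\phi_{a_1,v},\qquad
\phi_2=\phi_S(b_S\,\cdot)\otimes\bigotimes_{v\notin S}\phi_{a_2,v}.
$$

\begin{thm}[Main identity]\label{thm:mainid}
There is a $c\in\C^\times$ such that $\theta_{a_2}(f,\phi_2)=c\,\theta_{a_1}(f,\phi_1)$ for all $f\in\pi^{K'^S}$ and all $\phi_S$, and
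$$
|c|^2=\frac{\N(\f_{a_2})^{n^2/2}\,L(\frac12,\Pi\otimes\chi_{a_2})}{\N(\f_{a_1})^{n^2/2}\,L(\frac12,\Pi\otimes\chi_{a_1})}.
$$
\end{thm}

\begin{proof}
For $v\in S$ we have $\chi_{a_1,v}=\chi_{a_2,v}$, and the scaling by $b_v$ multiplies the local integral by $|a_2/a_1|_v^{-M/2}$. By (T3), Prop.\ \ref{prop:local} and the product formula, $\|\theta_{a_2}(f,\phi_2)\|^2$ is the displayed ratio times $\|\theta_{a_1}(f,\phi_1)\|^2$. Neither norm vanishes identically, by (T3) and Lem.\ \ref{lem:arch} below.

The representations $\Theta_{a_1}$ and $\Theta_{a_2}$ have the same local components. Outside $S$ this was noted after (T1), and in $S$ it follows by scaling. By (T2) they are equal as spaces of cusp forms. By Prop.\ \ref{prop:local} both lifts are fixed by $\tilde K_v$ for all $v\notin S$. So both lie in the same irreducible representation of $\Mp_{2n}(F_S)$. As functions of $(f,\phi_S)$ they have the same equivariance, and the uniqueness in (T1) makes them proportional.
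\end{proof}

\section{Rationality of the constant $c$}

We keep the setting of Sect.\ \ref{sect:mainid}, and write $b=(b_v)_{v\in S_\infty}\in(F\otimes\R)^\times$.

\subsection{A non-vanishing result}
Let $\mathcal U\subset V_\infty^n$ be the open set of those $y$ which, at each real place, span a non-degenerate subspace of dimension $n$ with positive definite orthogonal complement. It is non-empty because $n\geq2$. The group $G'_\infty$ acts properly on $\mathcal U$, and the stabilizers $G'_{y,\infty}$ are isomorphic to $\SO(n+1)^d$.

\begin{lem}\label{lem:arch}
There are $f_\infty\in\pi_\infty$ and $\phi_\infty\in C_c^\infty(\mathcal U)$ with $Z_{a_1,\infty}(f_\infty,\phi_\infty)\neq0$.
\end{lem}

\begin{proof}
We first find a vector fixed by $G'_{y,\infty}$. By the branching law, a representation of $\SO(l)$ whose highest weight has at most $r$ non-zero entries has a vector fixed by $\SO(l-r)$. This settles the definite places. At $v_0$, the restriction of $\pi_{v_0}$ to $\SO(2n-1)$ contains the tensor product of $\Sym^\bullet(\C^{2n-1})$ with the representation of highest weight $(\mu_{v_0,2},\dots,\mu_{v_0,n})$. By Pieri's rule this product contains the highest weight $(\mu_{v_0,2},\dots,\mu_{v_0,n-1},0)$. That weight has at most $n-2$ non-zero entries, which gives a vector fixed by $\SO(n+1)$.

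For $\phi_\infty\in C_c^\infty(\mathcal U)$ put
$$
\Phi(y)=\int_{G'_\infty}\phi_\infty(h^{-1}y)\,\tilde\chi_{a_1}(h)\,\pi_\infty(h)f_\infty\,dh .
$$
Integrating first along the orbits, we find that $Z_{a_1,\infty}(f_\infty,\phi_\infty)$ is the integral of $\|\Phi\|^2$ over $G'_\infty\backslash\mathcal U$ against a positive smooth measure. Let $f_\infty\neq0$ be fixed by $G'_{y,\infty}$, and let $\phi_\infty\geq0$ be a bump function at $y$ with small support. Then $\Phi(y)\neq0$.
\end{proof}

Take data as in the lemma, with $\theta_{a_1}(f,\phi_1)\neq0$. As $S_f$ is not empty, $\Sp_{2n}(F)\Mp_{2n}(F_{S_f})$ is dense in $\Mp_{2n}(\A)$ by strong approximation. After changing $\phi_{S_f}$ we may therefore assume $\theta_{a_1}(f,\phi_1)(1)\neq0$. By linearity we may also assume that $\phi_{S_f}$ takes rational values. Only rational points of $\mathcal U$ contribute to the theta series at $g=1$. So there is an $x_1\in V^n\cap\mathcal U$ such that the Fourier coefficient of index $T=a_1Q(x_1)$ is non-zero at $g=1$. By Thm.\ \ref{thm:mainid} there is then also an $x_2\in V^n$ with $T=a_2Q(x_2)$.

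We fix $\phi_{S_f}$, $x_1$ and $x_2$. We also fix an open compact subgroup $K'=K'_{S_f}K'^S$ whose factor $K'_{S_f}$ fixes the above $f$ and $\phi_{S_f}$ and lies in the kernel of $\tilde\chi_{a_1}$. By Witt's theorem there is a
\begin{equation}\label{eq:gamma}
\gamma\in G'_\infty\quad\text{with}\quad\gamma x_1=bx_2 .
\end{equation}
Define $\iota_i:\SO(T)\to G'$ by $\iota_i(t)x_i=x_it$ and $\iota_i(t)=1$ on $x_i^\perp$. Its image commutes with $G'_{x_i}$, and $\gamma\iota_1\gamma^{-1}=\iota_2$ over $F\otimes\R$. Put
$$
\delta(t)=\tilde\chi_{a_1}(\iota_1t)\,\tilde\chi_{a_2}(\iota_2t).
$$
This is the value of $\chi_{a_2/a_1}$ on the spinor norm of $t$.

\subsection{Vector-valued forms}
Let $U$ be a quadratic space of dimension $2r+1$, and let $\lambda=(\lambda_1,\dots,\lambda_r)$ be dominant. Write $R_\lambda(U)$ for the space of pluriharmonic polynomials on $U^r$ which are highest weight vectors of weight $\lambda$ for $\GL_r$. They are homogeneous of degree $\sum\lambda_i$, and they form the representation of $\SO(U)$ of highest weight $\lambda$. Put $R_v=R_{(\mu_{v,1},\dots,\mu_{v,n})}(V\otimes_{F,v}\C)$.

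In the definite case put $\mathcal R=\bigotimes_vR_v$.

In the indefinite case let $\check X$ be the quadric of isotropic lines in $V\otimes_{F,v_0}\C$. Let $X$ be the set of lines $z$ for which $z+\bar z$ is a negative definite plane. It has two components, exchanged by complex conjugation. Let $\mathcal V$ be the equivariant bundle on $\check X$ with fibres
$$
\mathcal V_z=z^{\otimes(\mu_{v_0,1}+2n-1)}\otimes R_{(\mu_{v_0,2},\dots,\mu_{v_0,n})}(z^\perp/z)\otimes\bigotimes_{v\neq v_0}R_v .
$$
It corresponds to the lowest $K$-type of the holomorphic part of $\pi_\infty$. Let $\mathcal R$ be the space of its holomorphic sections over $X$.

In both cases consider the smooth $G'(F)$-equivariant maps $s:G'(\A_f)\to\mathcal R$. Each gives automorphic forms $f(h)=\ell(h_\infty^{-1}s(h_f))$, where $\ell$ is a linear form on $\mathcal R$ in the definite case, and on a fibre of $\mathcal V$ in the indefinite case. Let $\mathcal M$ be the space of those $s$ for which these forms lie in $\pi$. Then $\mathcal M\cong\pi_f$, and the forms coming from $\mathcal M^{K'}$ span a dense subspace of $\pi^{K'}$. Let $\pr:\mathcal R\to\mathcal R$ be the average over the compact group $G'_{x_1,\infty}$.

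\begin{prop}\label{prop:sums}
The number $c$ is real. There are finite $\Q$-linear combinations $A_1,A_2$ of right translations by elements of $G'(\A_f)$ such that
\begin{equation}\label{eq:sums}
\delta(t)\,\pr\big(\gamma^{-1}(A_2s)(\iota_2t)\big)=c\,\pr\big((A_1s)(\iota_1t)\big)
\end{equation}
for all $s\in\mathcal M^{K'}$ and $t\in\SO(T)(\A_f)$. The right side is non-zero for $t=1$ and some $s$.
\end{prop}

\begin{proof}
Let $f\in\pi^{K'}$ and $\phi_\infty$ be arbitrary. The solutions of $a_iQ(y)=T$ form a single $G'(F)$-orbit. So the $T$-th Fourier coefficient of $\theta_{a_i}(f,\phi_i)$ at the element $t$ of the Levi factor is
$$
\int_{G'_{x_i}(F)\backslash G'(\A)}\phi_i(h^{-1}x_it)\,\tilde\chi_{a_i}(h)f(h)\,dh
=\tilde\chi_{a_i}(\iota_it)\int_{G'_{x_i}(F)\backslash G'(\A)}\phi_i(h^{-1}x_i)\,\tilde\chi_{a_i}(h)f(\iota_i(t)h)\,dh .
$$
The function $\phi_{i,f}(h^{-1}x_i)\tilde\chi_{a_i}(h)$ on $G'(\A_f)$ is $\Q$-valued and right $K'$-invariant. Its support is compact modulo $G'_{x_i}(\A_f)$. So the support consists of finitely many double cosets $G'_{x_i}(F)h_jK'$. The groups $G'_{x_i}(F)\cap h_jK'h_j^{-1}$ are finite, since $G'_{x_i,\infty}$ is compact. Up to the factor $\vol(K')$, the Fourier coefficient is therefore
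$$
\tilde\chi_{a_i}(\iota_it)\int_{G'_\infty}\phi_{i,\infty}(h^{-1}x_i)\,\tilde\chi_{a_i}(h)\,(A_if)(h\,\iota_i(t))\,dh ,
$$
with $A_i$ as in the statement and independent of $f$, $\phi_\infty$ and $t$.

For $i=2$ substitute $\gamma h$ for $h$, and absorb the sign $\tilde\chi_{a_2}(\gamma)$ into $A_2$. By \eqref{eq:gamma}, both integrals now contain the factor $\phi_\infty(h^{-1}x_1)\tilde\chi_{a_1}(h)$. This factor can be any test function on $G'_{x_1,\infty}\backslash G'_\infty$. Hence Thm.\ \ref{thm:mainid} gives, for all $h\in G'_\infty$,
$$
\delta(t)\int_{G'_{x_1,\infty}}(A_2f)(\gamma wh\,\iota_2(t))\,dw=c\int_{G'_{x_1,\infty}}(A_1f)(wh\,\iota_1(t))\,dw .
$$
By the choice of $x_1$, the right side is not identically zero for $t=1$. Apart from $c$, all coefficients in this identity are real, and $\overline\pi=\pi$. So $c$ is real. Taking $f$ from $\mathcal M^{K'}$ gives \eqref{eq:sums}, and the non-vanishing follows by density.
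\end{proof}

\subsection{The action of $\Aut(\C)$ on $\gamma$}
Let $\sigma\in\Aut(\C/\E)$. Since $b^2\in F$, we have ${}^\sigma b=\varepsilon b$ with $\varepsilon=(\varepsilon_v)\in\{\pm1\}^d$. By \eqref{eq:bmu} and \eqref{eq:gamma},
\begin{equation}\label{eq:kappa}
\sigma(b^\mu)=\varepsilon^\mu b^\mu,\qquad{}^\sigma\gamma=\gamma\kappa\quad\text{with }\kappa\in G'(F\otimes\C),\ \ \kappa x_1=\varepsilon x_1 .
\end{equation}
The element $\kappa$ normalizes $G'_{x_1}$, and $\kappa_v$ lies in $G'_{x_1}$ when $\varepsilon_v=1$. The next lemma deals with the places where $\varepsilon_v=-1$.

\begin{lem}\label{lem:sign}
Let $U=W\perp W'$ be a complex quadratic space with $\dim W=n+1$. Let $P$ be an $\SO(W)$-invariant polynomial on $U^n$, homogeneous of degree $l$. If $\kappa\in{\rm O}(U)$ is $-1$ on $W'$, then $\kappa P=(-1)^lP$.
\end{lem}

\begin{proof}
Any $n$ vectors of $W$ in general position are fixed by a reflection. So $P$ is invariant under ${\rm O}(W)$, and this group contains $-\kappa$.
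\end{proof}

\subsection{The definite case}

\begin{prop}\label{prop:def}
If $V$ is totally definite, then $c\,b^\mu\in\E$.
\end{prop}

\begin{proof}
The space $\mathcal R$ consists of polynomials on $V^n\otimes_\Q\C$. It is stable under $\sigma\in\Aut(\C/\E)$, because $\mu_{\sigma v}=\mu_v$. The map $\pr$ is the projection onto the invariants of a reductive group defined over $\Q$, so it commutes with $\sigma$. The map $s\mapsto{}^\sigma s=\sigma\circ s$ commutes with right translations, and it preserves $\mathcal M$ by Lem.\ \ref{lem:stable}.

Apply $\sigma$ to a non-zero instance of \eqref{eq:sums} with $t=1$. This gives
$$
\kappa^{-1}\pr\big(\gamma^{-1}(A_2{}^\sigma s)(1)\big)=\sigma(c)\,\pr\big((A_1{}^\sigma s)(1)\big)\neq0 .
$$
By Lem.\ \ref{lem:sign} with $W=x_1^\perp$, the element $\kappa$ acts on the image of $\pr$ by $\varepsilon^\mu$. Comparing with \eqref{eq:sums} for ${}^\sigma s$, we get $\sigma(c)=\varepsilon^\mu c$. By \eqref{eq:kappa}, $\sigma$ fixes $c\,b^\mu$.
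\end{proof}

\subsection{The indefinite case}
The pair $({\rm Res}_{F/\Q}G',X)$ is a Shimura datum with reflex field $v_0(F)$. The bundle $\mathcal V$ is defined over $\E_0=\E\,v_0(F)$. The elements of $\mathcal M$ are cuspidal sections of the associated automorphic vector bundle $[\mathcal V]$.

We use the canonical models of Harris \cite{Har} and Milne \cite[Chs.\ III, V]{Mil} in the following form. Let $k\subset\C$ contain the reflex field of a Shimura datum. An equivariant bundle $\mathcal J$ on the compact dual which is defined over $k$ gives an automorphic vector bundle $[\mathcal J]$ over $k$. The resulting action of $\Aut(\C/k)$ on sections preserves cusp forms. It commutes with right translations, with $k$-rational equivariant homomorphisms and differential operators, and with pull-back to subdata whose reflex field lies in $k$.

\begin{prop}\label{prop:indef}
In the indefinite case, $c\,b^\mu\in\E_0$.
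\end{prop}

\begin{proof}
{\it Step 1: Passage to CM points.}
The form $Q(x_1)$ on $F^n$ has signature $(n-2,2)$ at $v_0$. Choose a plane $P\subset F^n$ which is negative definite at $v_0$. Then $\SO(P)\subset\SO(T)$ is the norm one torus of a CM extension $F'/F$. If $p$ is one of the two isotropic lines of $P\otimes_{F,v_0}\C$, then $z_i=x_ip$ lies in $X$, and $\gamma z_1=z_2$. The two choices of $p$ put $z_1$ in the two different components of $X$.

Fix $s$ for which the right side of \eqref{eq:sums} is non-zero at $t=1$. By holomorphy we can choose $p$ and $r\geq0$ so that its $r$-jet at $z_1$ is non-zero.

The line $p$ defines a Shimura datum for $\SO(P)$, and both $\iota_1$ and $\iota_2$ are embeddings of this datum. Its reflex field is $F'$, embedded in $\C$ above $v_0$. Put $k=\E_0F'$. The points $z_i$ are $k$-rational, so the space $J_i$ of $r$-jets of sections of $\mathcal V$ at $z_i$ is defined over $k$. As $G'_{x_1}$ fixes $z_1$, the average $\pr$ induces a $k$-rational projection of $J_1$. This projection and the map $\gamma^{-1}:J_2\to J_1$ commute with $\SO(P)$. Let $j^r$ denote the $r$-jet operator. Then \eqref{eq:sums} gives a non-zero identity
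\begin{equation}\label{eq:jets}
\delta\cdot[\pr\circ\gamma^{-1}]\big(\iota_2^*j^rA_2s\big)=c\,[\pr]\big(\iota_1^*j^rA_1s\big)
\end{equation}
between sections of $[J_1]$ on the Shimura variety of $\SO(P)$.

\smallskip

{\it Step 2: Two signs.}
Let $\sigma\in\Aut(\C/k)$, and let $u$ be an id\`ele of $F'$ whose Artin symbol is the restriction of $\sigma$. By the reciprocity law, $\sigma$ acts on the Shimura variety of $\SO(P)$ as translation by $(u/\bar u)^{\pm1}$. The spinor norm of this element is $\N_{F'/F}(u)$. By class field theory, $\chi_{a_2/a_1}(\N_{F'/F}u)=\sigma(b_{v_0})/b_{v_0}=\varepsilon_{v_0}$. Hence
$$
{}^\sigma\delta=\varepsilon_{v_0}\delta .
$$

The element $\kappa$ of \eqref{eq:kappa} fixes $z_1$. We claim that it acts on $\pr(J_1)$ by $\varepsilon_{v_0}\varepsilon^\mu$. The definite places contribute $\varepsilon_v^{|\mu_v|}$, as in Prop.\ \ref{prop:def}. At $v_0$ let $U\cong z_1^\perp/z_1$ be the complexified orthogonal complement of $x_1P$. The cotangent space at $z_1$ is $z_1\otimes U$. So, under $\SO(P)\times\SO(U)$, the factor of $J_1$ at $v_0$ is
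$$
\bigoplus_{j=0}^r z_1^{\otimes(\mu_{v_0,1}+2n-1+j)}\otimes R_{(\mu_{v_0,2},\dots,\mu_{v_0,n})}(U)\otimes\Sym^jU .
$$
The product of the last two factors consists of polynomials on $U^{n-1}\times U$ of degree $\mu_{v_0,2}+\dots+\mu_{v_0,n}+j$. Suppose $\varepsilon_{v_0}=-1$. Then $\kappa_{v_0}$ is $-1$ on $z_1$, and by Lem.\ \ref{lem:sign} it acts on the invariants of the $j$-th summand by $(-1)^{|\mu_{v_0}|+2n-1+2j}$. This proves the claim.

\smallskip

{\it Step 3: Conclusion.}
By Lem.\ \ref{lem:stable} we have ${}^\sigma s\in\mathcal M^{K'}$. Apply $\sigma$ to \eqref{eq:jets}, and compare the result with \eqref{eq:jets} for ${}^\sigma s$. The two factors $\varepsilon_{v_0}$ from Step 2 cancel, and we get $\sigma(c)=\varepsilon^\mu c$. So $c\,b^\mu\in k$. This number is real by Prop.\ \ref{prop:sums}, and $k\cap\R=\E_0$.
\end{proof}

\section{Square classes of the central $L$-values}

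\subsection{}
For $a\in F^\times$ put
$$
L^*(a)=a^\mu\,\N(\f_a)^{n^2/2}\,L(\tfrac12,\Pi\otimes\chi_a).
$$

\begin{thm}\label{thm:square}
Let $F$ be totally real and $n\geq2$. Let $\Pi$ be a cohomological cuspidal representation of $\GL_{2n}(\A)$ with a $(1,\psi)$-Shalika model. For every class $\mathcal C$ there is an $\Omega_{\mathcal C}\in\C^\times$ with the following properties.
\begin{enumerate}
\item For all $a\in\mathcal C$ one has $L^*(a)=\Omega_{\mathcal C}\,c(a)^2$ with $c(a)\in\Q(\Pi)$.
\item If moreover $a\in\O$, then $c(a)$ is an algebraic integer.
\end{enumerate}
\end{thm}

\begin{proof}
If $L^*$ vanishes on $\mathcal C$, there is nothing to prove. Otherwise fix $a_1\in\mathcal C$ with $L^*(a_1)\neq0$.

The signature $\epsilon$ of $\chi_a$ is constant on $\mathcal C$. By \eqref{eq:gauss}, $\G(\chi_a)^2=\pm\N(\f_a)$ with a sign depending only on $\epsilon$. So there is a constant $\Omega'\neq0$ such that for $a\in\mathcal C$
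\begin{equation}\label{eq:link}
L^*(a)=\pm\,\Omega'\,a^\mu\,\N(\f_a)^{n(n+1)/2}\,L^{\alg}(0,\chi_a).
\end{equation}
In particular $L^*(a)/L^*(a_1)\in\E$, by \cite[Thm.\ 7.1.2]{GR}.

Let $a_2\in\mathcal C$ with $L^*(a_2)\neq0$. Since $c$ is real, Thm.\ \ref{thm:mainid} gives
$$
L^*(a_2)/L^*(a_1)=(c\,b^\mu)^2 .
$$
In the definite case $c\,b^\mu\in\E$ by Prop.\ \ref{prop:def}. In the indefinite case, $c\,b^\mu$ lies in $\E_0$ by Prop.\ \ref{prop:indef}, and its square lies in $\E$. As $[\E_0:\E]$ is odd by Sect.\ \ref{sect:V}, we again have $c\,b^\mu\in\E$. So (1) holds with $\Omega_{\mathcal C}=L^*(a_1)/B'^2$, for any positive integer $B'$.

If $a\in\O$, then $4a\in\f_a$, so $(4a)^\mu\in\prod_v v(\f_a)^{|\mu_v|}$. By \eqref{eq:link} and Thm.\ \ref{thm:int}, the numbers $L^*(a)/L^*(a_1)$ with $a\in\mathcal C\cap\O$ have a common denominator. Taking it for $B'$ gives (2).
\end{proof}

\section{Complementa}

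\subsection{Odd symmetric powers of elliptic curves}
Let $A/\Q$ be an elliptic curve of conductor $N_A$ without complex multiplication. By Newton--Thorne \cite{NT}, its $(2n-1)$-st symmetric power corresponds to a unitary cuspidal representation $\Pi$. It has weight $\mu=0$ and rationality field $\Q$, and it has a $(1,\psi)$-Shalika model by \cite[Sect.\ 8.1]{GR}. So Thm.\ \ref{thm:square} gives the following.

\begin{cor}\label{cor:sym}
Let $n\geq2$. Let $D$ run through the fundamental discriminants with a given sign and a given image in $\Q_p^\times/\Q_p^{\times2}$ for each $p\mid2N_A$. There is an $\Omega\neq0$ such that
$$
|D|^{n^2/2}\,L(n,\Sym^{2n-1}A\otimes\chi_D)=\Omega\,c_D^2\qquad\text{with }c_D\in\Z .
$$
In particular, every such central value is either zero or at least $|\Omega|\,|D|^{-n^2/2}$ in absolute value.
\end{cor}

\subsection{Siegel modular forms of genus two}
Let $\Phi$ be a cuspidal Siegel eigenform of genus two, full level and weight $\ell$, which is not a Saito--Kurokawa lift. Its transfer $\Pi$ to $\GL_4$ has a $(1,\psi)$-Shalika model and weight $(\ell-3,0,0,3-\ell)$; see \cite[Sect.\ 8.3]{GR}. Let $D$ run through the fundamental discriminants with a given sign and a given $2$-adic square class. Then $|D|^{\ell-1}L(\frac12,\Pi\otimes\chi_D)$ is a constant times the square of an integer of $\Q(\Pi)$. For $D<0$ the exponent agrees with B\"ocherer's formula \cite{FM}. Our statement also covers $D>0$, which that formula does not reach. This example belongs to the indefinite case of Sect.\ \ref{sect:V}.

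\subsection{The exponent in Theorem A}\label{sect:sharp}
Let $F=\Q$, let $\Pi$ be unramified and Borel-ordinary at $p$, and let $\frac12+m$ be a non-central critical point. Let $\chi$ run through the characters of a given sign and of conductor $p^c$, $c\geq1$. Up to a constant and $p$-adic units, the numbers $p^{c\,t_\infty(m)}L^{\alg}(m,\chi)$ are the values of a bounded measure \cite{DJR,BDW}. They are non-zero because the point is not central. By Weierstrass preparation their valuations are bounded. So in this situation Thm.\ \ref{thm:int} fails for any smaller exponent.

\subsection{Relation to the Bloch--Kato conjecture}\label{sect:BK}
The Bloch--Kato conjecture suggests a stronger form of Theorem B. There should be one period for each signature, and the class of $a$ should enter only through local Tamagawa factors at the places where $\Pi$ ramifies. We have not proved this. For $a_1$ and $a_2$ in different classes, $\Theta_{a_1}$ and $\Theta_{a_2}$ can be different members of a global packet, and one would have to compare their Petersson norms modulo squares. The dyadic places at which $\Pi$ is unramified lie in $S$ only because Prop.\ \ref{prop:local} is proved in odd residue characteristic.

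\end{document}
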